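\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sing}{Sing}

\title{Minimal models of log canonical foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30, 37F75}

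\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
We prove that a log canonical foliation of any rank on a $\Q$-factorial klt projective variety of any dimension admits a minimal model or a Mori fibre space.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to construct minimal models of foliations on complex projective varieties, with no restriction on the rank or on the dimension.

Let $\F$ be a foliation with mild singularities. If $K_\F$ is pseudo-effective, one expects it to become nef after finitely many divisorial contractions and flips. This is one of the two central questions of the survey \cite{CS26a}, and it is the problem behind the adjunction formula and the cone theorem of \cite{CS23}. We answer it as follows:

\begin{theorem}\label{t_main}
Let $X$ be a $\Q$-factorial klt projective variety, let $\F$ be a foliation on $X$ and let $\Delta\ge 0$ be a $\Q$-divisor such that $(\F,\Delta)$ is log canonical. Let $H$ be an ample $\Q$-divisor.

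Then we may run a $(K_\F+\Delta)$-MMP with scaling of $H$, and any such MMP terminates. Its outcome is a log canonical foliated pair $(\F',\Delta')$ on a $\Q$-factorial klt projective variety $X'$ such that
\begin{enumerate}
\item if $K_\F+\Delta$ is pseudo-effective, then $K_{\F'}+\Delta'$ is nef; and
\item otherwise, there is a contraction $X'\to Z$ with $\dim Z<\dim X'$ and $\rho(X'/Z)=1$ such that $-(K_{\F'}+\Delta')$ is ample over $Z$.
\end{enumerate}
\end{theorem}

Minimal models of foliations have been constructed on surfaces \cite{McQ08,Bru15} and on threefolds \cite{Spi20,CS21,SS22,CS20}. In higher dimensions, see \cite{McQ05} for rank one foliations on smooth stacks and \cite{ACSS,CHLX,LMX25} for algebraically integrable foliations. Smooth co-rank one foliations such that $K_\F$ is big or not pseudo-effective are treated in \cite{CS26b}. The case $T_\F=T_X$ is the minimal model conjecture for pairs, proved in \cite{BCHM} for klt pairs of general type and recently in \cite{OAI} in general.

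Since abundance fails for foliations \cite{McQ08}, we cannot replace nef by semi-ample in Item (1). On the other hand, pulling back $K_{\F'}+\Delta'$ to a common resolution gives:

\begin{corollary}
Set-up as in Theorem \ref{t_main}. Suppose that $K_\F+\Delta$ is pseudo-effective.

Then its pull-back to some resolution has a Zariski decomposition with rational coefficients. In particular, ${\rm vol}(K_\F+\Delta)\in\Q$.
\end{corollary}

\medskip

The main difficulty in the proof is that the usual induction is not available. Invariant divisors are log canonical centres, but the restriction of a log canonical foliation to an invariant divisor need not be log canonical. The example in \cite{CS23} is $x^2\partial_x+y^2\partial_y+z\partial_z$ along $\{z=0\}$. We therefore restrict to the normal bundle of the divisor, where the term $z\partial_z$ survives, see Lemma \ref{l_adj}.

We do not use any reduction of singularities of $\F$. Our replacement for vanishing theorems is a lifting theorem, Theorem \ref{t_lift}, which refines the pseudo-effectivity theorem of Campana and P\u aun \cite{CP19}. It shows that the steps of the MMP exist and are of Fano type, and that enough log canonical places can be extracted. A foliation usually has infinitely many log canonical centres, but we show that finitely many of them account for all those in the singular locus (Proposition \ref{p_finite}). Moreover, a flip which avoids these is also a flip in the classical sense (Lemma \ref{l_classical}).

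\medskip

We conclude by using the local phase theorem from the preprint \cite{OAI}, recalled in Theorem \ref{t_phase}. It is the only unpublished result on which we rely, and it is needed only for Item (1). The countability argument in Section \ref{s_end} is also taken from \cite{OAI}. The plan of Section \ref{s_term} follows Shokurov's special termination, see \cite{Fuj07}. Section \ref{s_wr} was suggested by the lifting of derivations and Pfaff fields to normalisations \cite{Sei66,ADK08,CS23}, and for Wronskians along a foliation we refer to \cite{Per01}.

\section{Preliminaries}

Our varieties are quasi-projective over $\C$. Valuations are real valued, trivial on $\C$ and possibly trivial. They carry the topology of pointwise convergence. A valuation is {\bf on $X$} if it has a centre on $X$, and it is {\bf divisorial} if it is a positive multiple of some $\ord_E$.

\subsection{Pfaff fields and valuations}
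Let $K$ be a function field of dimension $n$. A {\bf Pfaff field} of rank $r$ is a generator $\phi$ of $\bigwedge^rT$, where $T\subset{\rm Der}_\C K$ is an $r$-dimensional subspace closed under Lie bracket. We write
\[
\phi(f_1,\dots,f_r)\coloneqq\phi(df_1\wedge\dots\wedge df_r),\qquad
\phi[f_1,\dots,f_r]\coloneqq\frac{\phi(f_1,\dots,f_r)}{f_1\cdots f_r}.
\]
A rational volume form $\eta$ has a dual Pfaff field $\eta^{-1}$ of rank $n$. Given $\eta$, the {\bf divergence} $\delta\phi$ is defined by $\iota_{\delta\phi}\eta=d(\iota_\phi\eta)$. This form is closed and decomposable, so $\delta\phi$ is zero or a Pfaff field of rank $r-1$. Up to sign, $\delta\phi(f_2,\dots,f_r)$ is the divergence of the derivation $\phi(\cdot,f_2,\dots,f_r)$. Conditions on $\delta\phi$ below are void when $\delta\phi=0$.

For a valuation $v$ we set (cf. \cite{Tem16})
\[
v(\phi)\coloneqq\inf_{f_i\in K^*}v(\phi[f_1,\dots,f_r]),\qquad A_\eta(v)\coloneqq-v(\eta^{-1}).
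\]
Thus $-v(\phi)$ and $A_\eta(v)$ are lower semi-continuous. We say that $v$ is {\bf finite} if $A_\eta(v)<\infty$.

Suppose that $v$ is monomial in regular parameters $x_1,\dots,x_k$ at a point of a smooth model. Add units $x_{k+1},\dots,x_n$ whose residues form a transcendence basis at that point. The derivations $x_i\partial_{x_i}$ do not decrease $v$, and so
\begin{equation}\label{e_mon}
v(\phi)=\min_{|I|=r}v(\phi[x_I]).
\end{equation}

\begin{lemma}\label{l_approx}
Let $v$ be a non-trivial finite valuation.
\begin{enumerate}
\item There is a net of divisorial valuations $v_\alpha\to v$ such that $v_\alpha(\phi)\to v(\phi)>-\infty$ for every $\phi$. If $v$ is on $X$, we may assume that their centres on $X$ contain that of $v$.
\item If $v$ is $\Z$-valued, then it is divisorial.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v_\alpha$ be the monomial retractions of $v$ to log smooth models \cite[\S4]{JM12}. For every $f$ we eventually have $v_\alpha(f)=v(f)$. Testing on local coordinates at the centre of $v$ gives $A_\eta(v_\alpha)\le A_\eta(v)$ eventually. For a transcendence basis $x$ and a valuation $u$, set $e_x(u)\coloneqq A_\eta(u)+u(\eta^{-1}[x])\ge0$. By Cramer's rule, any $d\log f$ is a combination of the $d\log x_i$ with coefficients of value at least $-e_x(u)$. Hence
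\[
u(\phi)\ge\min_Iu(\phi[x_I])-re_x(u).
\]
Since $e_x(v)$ can be made arbitrarily small, $v_\alpha(\phi)\to v(\phi)>-\infty$. By \eqref{e_mon} we may perturb the weights to be rational, and (1) follows.

For (2), we repeatedly blow up the centre of $v$ on a smooth model. As long as the centre is not a divisor, this increases the value of the relative canonical divisor by at least one. That value is bounded because $v$ is finite.
\end{proof}

\subsection{Singularities}
We refer to \cite{KM98} for the singularities of pairs and to \cite{CS23} for foliations. We set $\epsilon(E)=0$ if the prime divisor $E$ is invariant, and $\epsilon(E)=1$ otherwise. Let $\F$ be the foliation defined by $\phi$ on a normal variety $X$. We take $K_\F=-\dv\phi$ and $K_X=\dv\eta$. In a {\bf foliated pair} $(\F,\Delta)$, the $\Q$-divisor $\Delta$ is effective and
\[
D\coloneqq K_\F+\Delta
\]
is $\Q$-Cartier. For a valuation $v$ on $X$ we define
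\[
a(v)\coloneqq-v(\phi)-v(D),\qquad A_{X,\Theta}(v)\coloneqq A_\eta(v)-v(K_X+\Theta),
\]
and $A_X\coloneqq A_{X,0}$. By \eqref{e_mon}, $A_{X,\Theta}$ is the usual log discrepancy, and $a(\ord_E)$ is the foliated discrepancy of $E$ plus $\epsilon(E)$. Thus $(\F,\Delta)$ is log canonical if and only if $a(v)\ge0$ for all divisorial, or equivalently all finite, $v$ on $X$. In this case, an {\bf lc place} of $(\F,\Delta)$ is a divisorial valuation with $a(v)=0$, and its centre is an {\bf lc centre}.

We recall that the lc centres of a log canonical pair $(X,\Theta)$ are finite in number and that the minimal ones are normal. The scheme-theoretic intersection of two reduced unions of lc centres is again such a union \cite[Chapters 4 and 7]{Kol13}. At most $k$ $\Q$-Cartier components of $\lfloor\Theta\rfloor$ pass through a point of codimension $k$ \cite[Theorem 18.22]{Kol92}.

For an ideal $\mathfrak b$ on a smooth variety, $c\in\Q_{>0}$ and a divisorial valuation $u$, the definition of multiplier ideals and subadditivity \cite[\S9.5]{Laz04} give
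\begin{equation}\label{e_mult}
c\,u(\mathfrak b)-A(u)\le u(\mathcal J(\mathfrak b^c))\le c\,u(\mathfrak b).
\end{equation}
Let $\fa_\bullet$ be a graded sequence of ideals on a klt variety $X$, and set $u(\fa_\bullet)\coloneqq\inf u(\fa_k)/k$. On a fixed resolution, $\mathcal J(\fa_k^{s/k})$ is independent of $k$ for $k$ sufficiently divisible. Thus, for any $\e>0$ and any sufficiently divisible $k$,
\begin{equation}\label{e_unif}
0\le u(\fa_k)/k-u(\fa_\bullet)\le\e A_X(u)\quad\text{for all divisorial $u$ on $X$}.
\end{equation}
If the $\fa_k$ are the base ideals of a big divisor $L$, we write $\sigma_u(L)$ for $u(\fa_\bullet)$.

\subsection{Gradings}\label{s_grad}
Let $\Lambda$ be a lattice and let $K[\Lambda]=\bigoplus K\chi^\lambda$. A valuation of its fraction field is {\bf homogeneous} if its value on an element of $K[\Lambda]$ is the minimum of its values on the homogeneous components. For any valuation $u$, there is a unique homogeneous $u^h$ which agrees with $u$ on homogeneous elements. If $\psi$ is a homogeneous Pfaff field then, by multilinearity, $u^h(\psi)$ may be computed on homogeneous elements. Hence $u^h(\psi)\ge u(\psi)$. In particular, $u^h$ is finite if $u$ is finite, and it is divisorial or trivial if $u$ is divisorial.

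Suppose that $\Lambda$ is freely generated by finitely many, and at least two, prime divisors on $X$, including the components of $K_X$, $K_\F$ and $\Delta$. We set
\[
R(X,\Lambda)\coloneqq\bigoplus_{L\in\Lambda}H^0(X,L)\chi^L,\qquad
\widetilde X\coloneqq\Spec_X\bigoplus_{L\in\Lambda}\OO_X(L).
\]
If $\chi_j$ are the characters of the generators, we define
\[
\tilde\phi\coloneqq\chi^{K_\F}\phi\wedge\bigwedge\chi_j\partial_{\chi_j},\qquad
\tilde\eta\coloneqq\chi^{-K_X}\eta\wedge\bigwedge d\log\chi_j.
\]
Both have trivial divisor on $\widetilde X$. If $\tilde u$ is homogeneous and restricts to $u$ on $K$, then
\begin{equation}\label{e_hom}
\tilde u(\tilde\phi)=u(\phi)+\tilde u(\chi^{K_\F}),\qquad A_{\tilde\eta}(\tilde u)=A_\eta(u)-\tilde u(\chi^{K_X}).
\end{equation}

\subsection{Results from the literature}
A projective contraction $X\to Z$ is of {\bf Fano type} if $K_X+\Theta\sim_{\Q,Z}0$ for some klt pair $(X,\Theta)$ with $\Theta$ big over $Z$. If $X$ is moreover $\Q$-factorial, then it is a relative Mori dream space \cite[Corollary 1.3.2]{BCHM}. Thus, over $Z$, multi-section rings are finitely generated, nef divisors are semi-ample, and any MMP for any divisor exists, terminates and preserves the Fano type condition.

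\begin{theorem}[{\cite[Theorem 1.3]{CP19}}, see also \cite{Cla17}]\label{t_CP}
Let $(S,\Theta)$ be a projective log smooth pair with coefficients in $[0,1]\cap\Q$ such that $K_S+\Theta$ is pseudo-effective. Let $\mathcal G$ be a foliation on $S$.

Then $K_{\mathcal G}+\Theta_{\rm n-inv}$ is pseudo-effective, where $\Theta_{\rm n-inv}$ is the non-invariant part of $\Theta$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{Xu20}}]\label{t_Xu}
Let $\fa_\bullet$ be a graded sequence of ideals on a klt pair $(X,\Theta)$. Let $x$ be a generic point of the closed set $\{y\mid\lct_y(X,\Theta;\fa_\bullet)\le c\}$.

Then $\lct_x(X,\Theta;\fa_\bullet)$ is computed by a quasi-monomial valuation with centre $x$.
\end{theorem}

Here we apply the cited result on the geometric generic fibre of a map under which $x$ becomes a closed point.

\begin{theorem}[{\cite[Local phase assertion]{OAI}}]\label{t_phase}
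Let $(V_i,o_i)$ be a sequence of Gorenstein klt germs of fixed dimension at least two, at closed points. Let $\gamma_i$ be an automorphism of finite order of an affine representative which fixes $o_i$, and suppose that $K_{V_i}$ has a semi-invariant generator.

Then, after passing to a subsequence, there are $C>0$, a positive integer $\ell$ and divisorial valuations $w_i$ centred at $o_i$ such that $A_{V_i}(w_i)\le C$ and
\[
w_i(h)\equiv\ell\theta\pmod\Z
\]
for every non-zero rational function $h$ with $\gamma_i^*h=e^{2\pi\sqrt{-1}\theta}h$.
\end{theorem}

\section{Wronskians}\label{s_wr}

\subsection{Stable rings}
Let $\phi$ be a Pfaff field of rank $r\ge1$ on $K$. Choose $x_1,\dots,x_r$ with $\phi(x)\ne0$, and let $\partial_1,\dots,\partial_r$ be the commuting derivations tangent to $\phi$ such that $\partial_ix_j=\delta_{ij}$. For $\ell\ge1$ set $N=\binom{\ell+r}{r}$, $N'=N\ell/(r+1)$ and
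\[
W_\ell(f_1,\dots,f_N)\coloneqq\det\big(\partial^\alpha f_j/\alpha!\big)_{|\alpha|\le\ell,\ j}\cdot\phi(x)^{N'}.
\]
This is the determinant of the $\ell$-jets of the $f_j$ along the leaves, so it does not depend on $x$. It is $\C$-multilinear and $W_1(1,f)=\phi(f)$. Moreover,
\begin{equation}\label{e_wr}
W_\ell(gf_1,\dots,gf_N)=g^NW_\ell(f),\qquad
W_\ell\big((f^\alpha)_{|\alpha|=\ell}\big)=\pm W_1(f_0,\dots,f_r)^{N'}.
\end{equation}
We need the second identity only if $W_1(f)\neq0$, and then it follows by taking $x_i=f_i/f_0$.

A $\C$-subalgebra $R\subset K$ is {\bf $\phi$-stable} if $W_\ell(R,\dots,R)\subset R$ for every $\ell$. If $\phi$ has no pole along a prime divisor $E$, then $\OO_E$ is $\phi$-stable, since the foliation is smooth at the generic point of $E$. Intersections of stable rings are stable.

\begin{lemma}\label{l_deg}
\begin{enumerate}
\item If $v$ is finite and $v(\phi)\ge0$, then $\OO_v$ is stable for $\phi$ and $\delta\phi$.
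\item Let $w=\ord_G$. The initial form $\bar\phi$ of $\phi$ is a Pfaff field on the fraction field of $\gr_wK$. If $R$ is $\phi$-stable, then $\gr_wR$ is $\bar\phi$-stable. The divergence of $\bar\phi$ with respect to $\bar\eta$ is zero or $\overline{\delta\phi}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $x$ with $w(\phi[x])=w(\phi)$. By Cramer's rule, the derivations $\theta_i=x_i\partial_i$ do not decrease $w$, so they induce commuting derivations of $\gr_wK$. We have
\[
\phi=\phi[x]\,\theta_1\wedge\dots\wedge\theta_r,\qquad W_\ell(f)=\det(\theta^\alpha f_j/\alpha!)\,\phi[x]^{N'}.
\]
Thus $w(W_\ell(f))\ge\sum w(f_j)+N'w(\phi)$, and the class of $W_\ell(f)$ in this degree is the Wronskian of the initial forms of the $f_j$.

Now take coordinates as in \eqref{e_mon}, with $\theta_i=x_i\partial_{x_i}$, and write $\phi=\sum c_I\theta_I$ and $\eta=g\bigwedge d\log x_i$. Then $\delta\phi=\sum\pm g^{-1}\theta_i(gc_I)\theta_{I\setminus i}$. This completes the proof of (2) and shows that $w(\delta\phi)\ge w(\phi)$. By Lemma \ref{l_approx}, both inequalities hold for finite valuations, which gives (1).
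\end{proof}

We say that a valuation $u$ is {\bf $\phi$-regular} if $\phi(\OO_u,\dots,\OO_u)\subset\OO_u$. For homogeneous $\phi$, this property passes from $u$ to $u^h$. The next proof adapts Berkovich's construction of multiplicative semi-norms \cite[Theorem 1.2.1]{Ber90}. Note that $R$ need not be Noetherian.

\begin{proposition}\label{p_val}
Let $R$ be a $\C$-algebra with fraction field $K$ which is stable for a family of Pfaff fields including $\eta^{-1}$. Let $h\in K^*$.

Then one of the following holds:
\begin{enumerate}
\item there are $0\ne g\in R$ and integers $0\le k_m=o(m)$ such that $g^{k_m}h^m\in R$ for all $m$; or
\item there is a valuation $u$, non-negative on $R$ and regular for every member of the family, such that $u(h)<0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a transcendence basis $x_1,\dots,x_n\in R$, and $0\ne g\in R$ such that $h$ and $\eta^{-1}(x)$ are units of $R_g$. For $f\in R_g$ set
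\[
\nu(f)\coloneqq\sup\{k\in\Z\mid f\in g^kR\},\qquad\rho(f)\coloneqq\lim\nu(f^m)/m\in\mathbb R\cup\{\infty\}.
\]
If $\rho(h)\ge0$ then (1) holds, so assume that $\rho(h)<0$. Then
\begin{gather*}
\rho(1)=0,\qquad\rho(f^m)=m\rho(f),\qquad\rho(ff')\ge\rho(f)+\rho(f'),\\
\rho(f+f')\ge\min\{\rho(f),\rho(f')\},\qquad\rho(W_1(f_0,\dots,f_r))\ge(r+1)\min\rho(f_i).
\end{gather*}
Only the last property needs comment. If $\lambda<\min\rho(f_i)$, then $\nu(f^\alpha)\ge\ell\lambda-O(1)$ for $|\alpha|=\ell$. By \eqref{e_wr}, $\nu(W_1(f)^{N'})\ge N(\ell\lambda-O(1))$, and we let $\ell\to\infty$.

If $\rho(s)<\infty$, then $\rho_s(f)\coloneqq\lim(\rho(s^mf)-m\rho(s))$ has the same five properties, by \eqref{e_wr}, and $\rho_s\ge\rho$. By Zorn's lemma there is a maximal function $u\ge\rho_h$ with these properties. Then $u_s=u$ for all $s$ with $u(s)<\infty$, so $u$ is additive on products. Since $\rho_h(h^{\pm1})=\pm\rho(h)$, we have $u(h)=\rho(h)<0$.

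Let $\mathfrak q$ be the prime ideal $\{u=\infty\}$. The derivation $\partial_{x_i}$ is a unit times $W_1(1,\cdot,x_1,\dots,\hat x_i,\dots,x_n)$, formed with $\eta^{-1}$. So it preserves $R_g$, and for $f\in\mathfrak q$ the value $u(\partial_{x_i}(h^kf))=ku(h)+u(\partial_{x_i}f)$ is bounded below as $k\to\infty$. Thus $\partial_{x_i}\mathfrak q\subset\mathfrak q$. A non-zero ideal contains a non-zero polynomial in $x$, so $\mathfrak q=0$ and $u$ is a valuation. By \eqref{e_wr}, the fifth property holds on all of $K$. Taking $f_0=1$ shows that $u$ is regular.
\end{proof}

If $R$ is graded and $h$ is homogeneous, then in (1) we may replace $g$ by its leading homogeneous component.

\begin{lemma}\label{l_reg}
Let $u$ be a non-trivial valuation which is regular for $\phi$ and $\eta^{-1}$.

Then either $u(\phi)\ge0$ and $A_\eta(u)\le0$ or, after rescaling, $u=\ord_E$ with $u(\phi)\ge-1$ and $A_\eta(u)\le1$. If $u=\ord_E$ and $u(\phi)=-1$, then
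\begin{enumerate}
\item there is a derivation $\partial$ of $\OO_u$, tangent to $\phi$, such that $\partial f/f\notin\OO_u$ whenever $u(f)\ne0$; and
\item if $u$ is also $\delta\phi$-regular, then $A_\eta(u)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
If the value group is dense then, for any $\e>0$, the group $K^*$ is generated by elements with value in $[0,\e)$. Since $\phi[\cdot]$ is additive on products in each argument, $u(\phi)\ge-r\e$, and likewise for $\eta^{-1}$.

If the value group is $\Z$, then $K^*$ is generated by units and a uniformiser $\pi$. This gives the stated bounds, and $u$ is divisorial by Lemma \ref{l_approx}. If $u(\phi)=-1$, there are units $y_2,\dots,y_r$ such that $\partial=\phi(\cdot,y)$ sends $\pi$ to a unit, proving (1). Modulo $\OO_u$, the divergence $\pm\delta\phi(y)$ of $\partial$ equals $\ord_E(\eta)\,\partial\pi/\pi$, proving (2).
\end{proof}

\subsection{A lifting theorem}

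\begin{theorem}\label{t_lift}
Let $X$ be a normal variety, projective over an affine variety $Z$, and let $(\F,\Delta)$ be a foliated pair on $X$. Let $\Gamma,M\ge0$ be $\Q$-Cartier $\Q$-divisors such that $K_X+\Gamma-M\sim_\Q0$ and $(X,\Gamma-M)$ is sub-log canonical. Let $w$ be the trivial valuation or an lc place of $(X,\Gamma-M)$, and let $v_1,\dots,v_p$ be finite valuations on $X$.

Then there are a Cartier divisor $H_0$, rational numbers $\e_q\to0$ and $\Q$-divisors $\Gamma_q\ge\Delta$ with $\Gamma_q\sim_\Q D+\Gamma+\e_qH_0$ such that
\[
\lim w(\Gamma_q)=w(\Gamma)-a(w),\qquad\liminf v_j(\Gamma_q)\ge v_j(\Gamma)-a(v_j).
\]
If $X$ is affine, we may take $H_0$ principal.
\end{theorem}
\begin{proof}
Write $m(K_X+\Gamma-M)+\dv f=0$ with $m$ sufficiently divisible, and set $b(u)\coloneqq A_\eta(u)+u(f)/m$. We may assume that $b(u)\ge0$ for all divisorial valuations of $K=\C(X)$, and not only for those on $X$. Indeed, add to $\Gamma$ the pull-back of a general $\Q$-divisor of large degree and small coefficients on the affine space containing $Z$. This increases $b$ at infinity as much as we wish. It changes neither $w(\Gamma)$ nor the class of $\Gamma$, and it does not decrease $v_j(\Gamma)$.

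We may assume that $w$ is trivial or $w=\ord_G$. Let $\kappa$ be its residue field. The residue of $f\eta^{\otimes m}$ is a pluricanonical form on $\kappa$. Its log discrepancy, divided by $m$, is a function $b_\kappa$ which is non-negative by adjunction on a log resolution.

\medskip

We first construct a stable ring. Rescale $v_j$ so that $d_j\coloneqq-v_j(\phi)\in\Z$, and choose integers $e_j\ge A_\eta(v_j)$. Take $\Lambda$ as in Section \ref{s_grad}, containing an ample divisor and the components of $\Gamma$. With new variables $t_1,\dots,t_p$, set
\[
R\coloneqq\bigoplus_{(L,k)\in\Lambda\oplus\Z^p}\{g\in H^0(X,L)\mid v_j(g)+k_j\ge0\text{ for all }j\}\,\chi^Lt^k,
\]
and $\phi_1\coloneqq t^d\tilde\phi$, $\eta_1\coloneqq t^{-e}\tilde\eta\wedge\bigwedge d\log t_j$. The ring $R$ is the intersection of $\OO(\widetilde X\times\Gm^p)$ with the valuation rings of homogeneous extensions of the $v_j$. By Lemma \ref{l_deg}(1), it is stable for $\phi_1$, $\delta\phi_1$ and $\eta_1^{-1}$.

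Extend $w$ homogeneously by $w(\chi^Lt^k)=0$, and denote initial forms by a bar. By Lemma \ref{l_deg}(2), $\bar R\coloneqq\gr_wR$ is stable for $\bar\phi\coloneqq\bar\phi_1$, for $\delta\bar\phi$ and for $\bar\eta^{-1}$, where $\bar\eta\coloneqq\bar\eta_1$. It is a graded subring of $\kappa[\bar\Lambda]$, where $\bar\Lambda=\Lambda\oplus\Z^p\oplus w(K^*)$, and has the same fraction field.

Below, $\bar u$ denotes a finite homogeneous valuation which is non-negative on $\bar R$, and $u$ its restriction to $\kappa$. The ring $R$ contains $s=\chi^{m\Gamma}$ and, for suitable $k$, the element $s'=f\chi^{m(K_X+\Gamma)}t^k$. Up to a monomial in $t$, the form $(s'/s)\eta_1^{\otimes m}$ is the product of $f\eta^{\otimes m}$ and an invariant form on the torus. Hence
\begin{equation}\label{e_b}
b_\kappa(u)\ge A_{\bar\eta}(\bar u)-\bar u(\bar s)/m\qquad\text{if $\bar u(t_j)=0$ for all $j$}.
\end{equation}

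\medskip

Next, we produce sections on the residue field. The foliation defined by $\bar\phi$ is torus invariant, so it projects to a foliation $\mathcal G$ on $\kappa$. Contracting $\bar\phi$ with $d\log$ of suitable characters and restricting to $\kappa$, we obtain $y\psi$. Here $\psi$ defines $\mathcal G$, and $y$ is homogeneous of the same degree as $\bar\phi$. Thus
\begin{equation}\label{e_y}
\bar u(y)+u(\psi)\ge\bar u(\bar\phi).
\end{equation}

Fix a smooth projective model $S$ of $\kappa$ and a volume form $\eta_S$. Let $H_S$ be $\dim S+1$ times a very ample divisor. On any sufficiently high log resolution $S'\to S$, the divisor $\Theta=\sum_P(1-b_\kappa(P))P$ has coefficients at most one and $K_{S'}+\Theta\sim_\Q0$. By Theorem \ref{t_CP}, applied to the positive part of $\Theta$,
\[
Q\coloneqq-\sum_P\big(\ord_P(\psi)+\epsilon(P)\min\{1,b_\kappa(P)\}\big)P
\]
is pseudo-effective. Here $\ord_P(\psi)$ is meant in the sense of \eqref{e_mon}.

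Fix a multiple $\ell$ of $m$. We have $H^0(S',K_{S'}+\lceil\ell Q\rceil+H_S)\ne0$ by Nadel vanishing \cite[\S11.2]{Laz04}, since a non-zero Hilbert polynomial has at most $\dim S$ roots. These are finite dimensional subspaces of $\kappa$ which decrease as $S'$ increases, so they have a common element $h\ne0$. Thus, for every divisorial valuation $u=c\ord_P$ of $\kappa$,
\begin{equation}\label{e_h}
u(h)>\ell\big(u(\psi)+\gamma(u)\big)-A_{\eta_S}(u)-u(H_S),
\end{equation}
where $\gamma(u)\coloneqq\epsilon(P)\min\{c,b_\kappa(u)\}$. By Lemma \ref{l_approx}, the non-strict inequality holds for all other finite $u$, if we set $\gamma(u)=0$.

There is a homogeneous $0\ne g\in\bar R$, independent of $\ell$ and $\bar u$, such that
\[
A_{\eta_S}(u)+u(H_S)\le A_{\bar\eta}(\bar u)+\bar u(g).
\]
Indeed, $A_{\eta_S}(u)+u(H_S)-A_{\bar\eta}(\bar u)$ is the value of one of finitely many homogeneous elements, and we take for $g$ a common multiple of them. Set $\bar h\coloneqq h\,y^\ell\,\bar s^{\ell/m}g$. By \eqref{e_y} and \eqref{e_h},
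\begin{equation}\label{e_hbar}
\bar u(\bar h)\ge\ell\beta-A_{\bar\eta}(\bar u),\qquad\text{where }\beta\coloneqq\bar u(\bar\phi)+\gamma(u)+\bar u(\bar s)/m.
\end{equation}
The inequality is strict if $u$ is divisorial. If $u$ is trivial, we directly have $\bar u(\bar h)\ge\ell\beta$.

\medskip

We claim that $\bar u(\bar h)\ge0$ if $\bar u$ is regular for $\bar\phi$, $\delta\bar\phi$ and $\bar\eta^{-1}$. In the first case of Lemma \ref{l_reg} this is clear. In the second case, $\bar u$ is $\Z$-valued, $A_{\bar\eta}(\bar u)\le1$ and $u$ is divisorial or trivial. So it suffices to show that $\beta\ge0$, and we may assume that $\bar u(\bar\phi)=-1$.

Let $\partial$ be as in Lemma \ref{l_reg}. Since $\partial t_j=0$, we have $\bar u(t_j)=0$. Then \eqref{e_b} gives $b_\kappa(u)+\bar u(\bar s)/m\ge1$. If $u$ is trivial, then $b_\kappa(u)=0$ and we are done. Otherwise $u=c\ord_P$ with $c\ge1$. On $\OO_P$, the derivation $\partial$ is an $\OO_{\bar u}$-combination of local generators of $T_{\mathcal G}$. As $\partial\pi/\pi\notin\OO_{\bar u}$ for a local equation $\pi$ of $P$, the divisor $P$ is not invariant. Hence $\gamma(u)\ge\min\{1,b_\kappa(u)\}$, and the claim follows.

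\medskip

By the claim and homogenisation, Item (1) of Proposition \ref{p_val} holds for $\bar h$. Thus $\deg\bar h$ lies in the closed cone spanned by the degrees of $\bar R$. Dividing by $\ell$ and letting $\ell\to\infty$, so does $(K_\F+\Gamma,d,w(\phi))$. In other words, there are non-zero elements $h_q\chi^{L_q}t^{k_q}\in R$ and $m_q\in\Q_{>0}$ such that
\[
(L_q,k_q,w(h_q))/m_q\longrightarrow(K_\F+\Gamma,d,w(\phi)).
\]
Let $H_0\ge0$ be a Cartier divisor containing the generators of $\Lambda$. Choose $\e_q\to0$ with $L_q/m_q\le K_\F+\Gamma+\e_qH_0$. We conclude by taking
\[
\Gamma_q\coloneqq\tfrac1{m_q}\dv h_q+D+\Gamma+\e_qH_0.\qedhere
\]
\end{proof}

\begin{corollary}\label{c_pair}
Let $X$ be $\Q$-factorial and klt, let $(\F,\Delta)$ be log canonical and let $B$ be a reduced invariant divisor.
\begin{enumerate}
\item $(X,\Delta)$ is log canonical.
\item If $(X,\Delta+B)$ is log canonical, then its lc places are lc places of $(\F,\Delta)$.
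\item Otherwise, some lc place $w$ of $(\F,\Delta)$ has $A_{X,\Delta+B}(w)<0$.
\end{enumerate}
\end{corollary}
\begin{proof}
We work on a small affine open subset. Suppose that the threshold $c$ of $\Delta+B$ is at most one and that $w$ computes it. Apply Theorem \ref{t_lift} with $\Gamma=c(\Delta+B)$, $M=0$ and the $v_j$ given by the components of $B$. Then $\Gamma_q\ge\Delta+(c-o(1))B$, and so $0\le a(w)\le(c-1)w(\Delta)$. All three items follow.
\end{proof}

\section{Running the MMP}

\begin{proposition}\label{p_adjoint}
Let $X$ be a klt variety, projective over $Z$, and let $(\F,\Delta)$ be log canonical. Let $M$ and $H$ be $\Q$-Cartier $\Q$-divisors and set $L\coloneqq M-K_X$. Suppose that, over $Z$, $H$ is ample, $M+H$ is big and $L-\mu(D+H)$ is ample for some $\mu>0$.

Then $L$ is big over $Z$ and there is $\beta<1$ such that, for all divisorial $u$ on $X$,
\[
\sigma_u(L)\le\beta\big(A_X(u)+\sigma_u(M+H)\big).
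\]
\end{proposition}
\begin{proof}
We may assume that $Z$ is affine. For $t\ge0$ set $L_t=L+tH$ and $M_t=M+tH$. When $L_t$ is big, let
\[
\beta(t)\coloneqq\sup_u\frac{\sigma_u(L_t)}{A_X(u)+\sigma_u(M_t+H)}.
\]
The functions $\sigma_u/A_X(u)$ are convex in $t$ and locally bounded uniformly in $u$. So $\beta$ is continuous, and it vanishes for $t$ larger than some $t_0$. Choose $0<2\e<\min\{1,1/\mu\}$ such that $H+(1-c)L_t$ is ample whenever $t\le t_0$ and $|c-1|<2\e$.

Suppose that $|\beta(t)^{-1}-1|<\e$ for a rational $t$. For $k$ sufficiently divisible, let $k\Gamma_0\in|kL_t|$ and $kM'\in|k(M_t+H)|$ be general. Let $c$ be the threshold of $\Gamma_0$ with respect to $(X,-M')$, computed by $w$. By \eqref{e_unif}, as $k$ grows, $c\to\beta(t)^{-1}$. Since $A_X(w)\le c\,w(\Gamma_0)$, we also have $w(\Gamma_0)/\sigma_w(L_t)\to1$.

Take a general $H'\sim_\Q H+(1-c)L_t$ and apply Theorem \ref{t_lift} to $\Gamma=c\Gamma_0+H'$, $M'$ and $w$. Since $(1+1/\mu)L_t-(D+\Gamma)$ is ample,
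\[
(1+1/\mu)\sigma_w(L_t)\le\lim w(\Gamma_q)\le c\,w(\Gamma_0),
\]
a contradiction. By continuity, $\beta(t)\le(1+\e)^{-1}$ whenever $L_t$ is big.

For any such rational $t$, we may therefore apply Theorem \ref{t_lift} with $c=1$ and $w$ trivial. It follows that $D+L_t+H$ is pseudo-effective. This condition is closed in $t$ and implies that $L_t$ is big. Thus $L_t$ is big for all $t\ge0$.
\end{proof}

\begin{corollary}\label{c_FT}
Let $\pi\colon Y\to X$ be a birational Fano type contraction between varieties projective over $Z$, with $Y$ $\Q$-factorial. Let $(\F,\Delta)$ be a log canonical foliated pair on $Y$ with $D=\pi^*D_X$. Let $N$ be an $\mathbb R$-Cartier divisor on $X$ which is nef over $Z$, and suppose that $N-\e D_X$ is ample over $Z$ for some $\e>0$.

Then $N$ is semi-ample over $Z$, and $Y$ is of Fano type over its ample model.
\end{corollary}
\begin{proof}
Let $Y'$ be the ample model of $-K_Y$ over $X$. It is klt, and the induced foliated pair is crepant to $(\F,\Delta)$. For $m\gg0$, the divisor $mN-K_{Y'}-m\e D_X$ is ample on $Y'$ over $Z$. Take a small ample $H$ on $Y'$. Then Proposition \ref{p_adjoint} applies to every $\Q$-divisor $M$ close to $mN$, and $M+H$ is ample. By \eqref{e_unif} and convexity, there is a klt pair $(Y',\Theta')$ with $\Theta'$ big over $Z$ and $K_{Y'}+\Theta'\sim_{\mathbb R,Z}mN$.

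The map $Y\dashrightarrow Y'$ is $(-K_Y)$-non-positive, so the crepant transform of $\Theta'$ on $Y$ is effective and big over $Z$. We conclude by the base point free theorem \cite[Theorem 3.9.1]{BCHM}.
\end{proof}

We add and compare $\Q$-Cartier divisors on birational varieties by pulling them back to a common model.

\begin{theorem}\label{t_run}
Set-up as in Theorem \ref{t_main}.

Then we may run a $D$-MMP $X=X_0\dashrightarrow X_1\dashrightarrow\cdots$ with scaling of $H$. For any such MMP, the $X_i$ are $\Q$-factorial and klt, the contractions are of Fano type and the scaling numbers $\lambda_i$ are rational. If the MMP is infinite, then $\lambda_i\to0$.
\end{theorem}
\begin{proof}
Suppose that $D_i+\lambda H_i$ is semi-ample, with $\lambda>0$, and that $X_i$ is of Fano type over its ample model $Z$. This holds for $i=0$ and $\lambda\gg0$. The steps with scaling number $\lambda$ form a $D$-MMP over $Z$. So they exist, and end either with a Mori fibre space or with a model $X_j$ on which $D_j$ is semi-ample over $Z$.

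In the latter case $X_j\to Z$ is birational, as $H_j$ is big. For $t$ slightly less than $\lambda$, the divisor $D_j+tH_j$ is the pull-back of an ample divisor on the ample model $X'$ of $D_j$ over $Z$. If the next scaling number $\lambda'$ is positive, we apply Corollary \ref{c_FT} to $X_j\to X'$ and
\[
N=D_j+\lambda'H_j=(1-\lambda'/t)D_j+(\lambda'/t)(D_j+tH_j).
\]
So we may continue. As $N$ is semi-ample but not ample on $X'$, it vanishes on a curve, and $\lambda'\in\Q$.

The $l$-th step is $(D_l+\lambda_lH_l)$-trivial. Hence, for rational $t>\inf\lambda_i$ and $k$ sufficiently divisible, the base ideal of $|k(D+tH)|$ defines on a common resolution the divisor $kF(t)$, where
\begin{equation}\label{e_F}
F(t)\coloneqq\sum_{\lambda_l>t}(1-t/\lambda_l)(D_l-D_{l+1}).
\end{equation}

\medskip

Suppose that the MMP is infinite and $\lambda\coloneqq\lim\lambda_i>0$. Each scaling number occurs finitely often, so $\lambda_i>\lambda$ for all $i$. Let $H'$ be a positive rational multiple of $H$ such that $\frac\lambda2H-H'$ is ample, and choose an integer $\mu\gg0$. Then choose rational numbers $t_1<\lambda<t_2$ so close that $H'-\mu(t_2-t_1)H$ is ample. Proposition \ref{p_adjoint} applies to $M=\mu(D+t_1H)$ and $H'$.

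Let $p\colon W\to X$ be a log resolution of $|kL|$, with $k$ sufficiently divisible, and let $kP$ be a general member of the free part. Write $K_W+P+\sum\gamma_GG\sim_\Q p^*M$. By \eqref{e_unif}, $\gamma_G-\sigma_G(M+H')<1$. So we may choose rational numbers $\theta_G<1$ with
\[
\max\{0,\gamma_G-\sigma_G(M+H')\}\le\theta_G\le\max\{0,\gamma_G\}.
\]
Then $\Theta=P+\sum\theta_GG$ is big and $(W,\Theta)$ is klt. For $t\in[t_1,t_2]$, the divisors $K_W+\Theta+\mu(t-t_1)p^*H$ and $\mu(D+tH)$ have the same sections in divisible degrees, since we only added exceptional divisors and removed fixed ones. By \cite[Corollary 1.1.9]{BCHM}, the corresponding bigraded ring is finitely generated. Thus there is $\e>0$ such that $\sigma_u(D+tH)$ is affine on $(\lambda,\lambda+\e)$ for every $u$. This contradicts \eqref{e_F}.
\end{proof}

\section{Log canonical centres}

\subsection{From valuations to divisors}

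\begin{proposition}\label{p_div}
Let $(\F,\Delta)$ be a log canonical foliated pair on a klt variety $X$. Let $\Theta\ge0$ be a $\Q$-Cartier $\Q$-divisor such that $(X,\Theta)$ is klt and $\Theta_{\rm n-inv}\le\Delta$. Let $v$ be a non-trivial finite valuation on $X$ with $a(v)=0$, and set $\fa_k\coloneqq\{f\mid v(f)\ge k\}$. Let $x$ be a generic point of one of the sets $\{y\mid\lct_y(X,\Theta;\fa_\bullet)\le c'\}$, and let $c$ be the threshold at $x$.

Then, for any $\e>0$, there is an lc place $\ord_E$ of $(\F,\Delta)$ with centre $x$ such that
\[
A_{X,\Theta}(\ord_E)-c\,\ord_E(\fa_\bullet)<\e.
\]
In particular, the centre of $v$ is an lc centre.
\end{proposition}
\begin{proof}
We freely shrink $X$ to an affine neighbourhood of $x$, and write $A=A_{X,\Theta}$. By Theorem \ref{t_Xu}, there is a quasi-monomial $w$ with centre $x$ such that $w(\fa_\bullet)=1$ and $A(w)=c$. We claim that $a(w)=0$.

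Otherwise, there is a divisor $P=-\dv\phi[f_1,\dots,f_r]-D$ with $w(P)>0$. Note that $u(P)\le a(u)$ for all $u$. Write $P=P^+-P^-$ with $P^\pm$ effective and $\Q$-principal. Let $\theta>0$ be a small rational number, so that $A(u)-\theta u(P)\ge A(u)/2$ for all $u$.

Let $c_k$ be the threshold at $x$ of $\fa_k^{1/k}$ with respect to $(X,\Theta+\theta P)$. It is computed by a divisorial $w_k$ with $w_k(\fa_k)=k$. Testing on $w$ gives $c_k\le c-\theta w(P)$, and so $A(w_k)\le2c$. By \eqref{e_unif}, $w_k(\fa_\bullet)\to1$ as $k$ becomes divisible. Thus
\[
\theta a(w_k)\ge\theta w_k(P)=A(w_k)-c_k\ge c\,w_k(\fa_\bullet)-c_k\ge\theta w(P)-o(1).
\]

On the other hand, let $s\in\fa_k$ be general. We apply Theorem \ref{t_lift} to
\[
\Gamma=\Theta+\theta P^++\tfrac{c_k}k\dv s,\qquad M=\theta P^-
\]
and $w_k$, taking for the $v_j$ the valuation $v$ and the invariant components of $\Theta$. As $q\to\infty$, the divisors $\Gamma_q-(1-o(1))\Theta$ are effective and $\Q$-principal, with $v$-value at least $c_k-o(1)$. Hence
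\[
w_k(\Gamma)-a(w_k)\ge w_k(\Theta)+c_kw_k(\fa_\bullet).
\]
Therefore $a(w_k)\le\theta w_k(P^+)+o(1)$. Since $A(w_k)\le2c$, the number $w_k(P^+)$ is bounded independently of $k$ and $\theta$. For small $\theta$ we get a contradiction, and the claim follows.

\medskip

Write $w$ as a monomial valuation with $\Q$-independent weights. By \eqref{e_mon}, near $w$ the function $a$ is a rational linear form in the weights, so it vanishes identically there. The function $A(u)-c\,u(\fa_\bullet)$ is convex and homogeneous near $w$, hence Lipschitz, and it vanishes at $w$. We conclude by taking an integral weight vector sufficiently close to the ray through $w$.
\end{proof}

\subsection{Finiteness}
In this subsection, $V$ is an affine klt variety, $\eta$ is a volume form with trivial divisor and $\phi$ is a Pfaff field without poles. We fix an effective $\Q$-principal divisor $\Delta'$ and suppose that
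\[
a(v)=-v(\phi)-v(\Delta')\ge0
\]
for all divisorial $v$ on $V$. This means that the foliated pair with boundary $\dv\phi+\Delta'$ is log canonical. We also fix a closed subset $\Sigma\subsetneq V$ containing $\sing V$, the zeros of $\phi$ and the support of $\Delta'$.

The next lemma thickens a valuation in the directions transverse to the leaves. The linear estimate in its proof is in the spirit of \cite{GL73,DR80}.

\begin{lemma}\label{l_thick}
There are an ideal $I$ with zero set $\Sigma$ and a constant $C$ with the following property. For any divisorial $v$ on $V$ with $v(I)>0$, there is a divisorial $v'$ on $V$ such that $v'\le v$ on $\OO(V)$ and
\[
v'(I)=v(I),\qquad a(v')\le a(v),\qquad A_V(v')\le a(v)+Cv(I).
\]
\end{lemma}
\begin{proof}
Cover $V\setminus\Sigma$ by finitely many principal open subsets $V_g$, on each of which there are $y_1,\dots,y_n\in\OO(V)$ such that $\eta^{-1}(y)$ and $\phi(y_1,\dots,y_r)$ are units. Let $I$ be generated by these $g$, and pick one with $\gamma\coloneqq v(g)=v(I)$. On $V_g$ the foliation is defined by forms
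\[
\omega_j=dy_j-\sum_{i\le r}p_{ji}\,dy_i\qquad(j>r).
\]
Below, $C$ denotes various constants independent of $v$, and $\partial^\beta$ denotes derivatives in $y_{r+1},\dots,y_n$. We have $v(\partial^\beta f)\ge-C|\beta|\gamma$ for all $f\in\OO(V)$.

Choose $x$ and $\theta_1,\dots,\theta_r$ for $v$ as at the start of the proof of Lemma \ref{l_deg}. Consider the homomorphism $\Phi\coloneqq\exp(\sum z_l\theta_l)\colon K\to K[[z]]$. For a power series over $K$, let $\tilde v$ be the infimum of the values of its coefficients. This is a valuation on the series for which it is bounded below, and $\tilde v(\Phi f)=v(f)$.

We now move to the nearby leaves. Fix an integer $m\gg0$ and variables $\zeta_{r+1},\dots,\zeta_n$. By the formal Frobenius theorem, there is a homomorphism
\[
\Psi\colon\OO(V_g)\to K[[z,\zeta]],\qquad\Psi f=\sum_\beta\Phi(\partial^\beta f)\,e^\beta/\beta!,
\]
where the vector $e=(e_j)_{j>r}$ of power series satisfies $e(0,\zeta)=g^m\zeta$ and
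\begin{equation}\label{e_ode}
\partial e_j/\partial z_l=\sum_i(\Psi p_{ji}-\Phi p_{ji})\,\Phi(\theta_ly_i).
\end{equation}

\medskip

We first bound the linear part of \eqref{e_ode}. Let $\nabla_l$ be the Lie derivative along $\theta_l$, acting on the $K$-span of the $\omega_j$, and write $\nabla^\alpha\omega=G_\alpha\omega$. The linearised system has fundamental solution $Y=\sum G_\alpha z^\alpha/\alpha!$. The matrix of $\nabla_l$ has value at least $-C\gamma$.

The operator $\nabla=\nabla_l$ preserves a lattice, namely the one cut out by the $\OO_v$-span of all $d\log f$. It follows that the first linear relation $\nabla^d\omega_j=\sum_{i<d}c_i\nabla^i\omega_j$ has $c_i\in\OO_v$. Indeed, suppose that $\lambda\coloneqq\min v(c_i)/(d-i)<0$, and give $\nabla^i\omega_j$ the value $i\lambda$. On the associated graded space, $\nabla$ acts linearly, with degree $\lambda$, by a non-nilpotent companion matrix. So its powers are unbounded, a contradiction.

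Since $d\le n$, the matrices of all the powers of $\nabla_l$ have value at least $-C\gamma$. By the Leibniz rule, $\tilde v(Y)\ge-C\gamma$. The same argument for the dual connection gives $\tilde v(Y^{-1})\ge-C\gamma$.

Substitute $e=g^mYe'$ in \eqref{e_ode}. The linear terms cancel, and the terms of degree $b\ge2$ in $e'$ have value at least $((b-1)m-Cb)\gamma$. This is non-negative if $m$ is large, independently of $v$. As $e'(0,\zeta)=\zeta$ and $\Q\subset\OO_v$, the series $e'$ has coefficients in $\OO_v$. So $\tilde v(e)\ge(m-C)\gamma$, and we may assume that $\tilde v(\Psi f-\Phi f)>\gamma$ for all $f\in\OO(V)$.

\medskip

Set $v'\coloneqq\tilde v\circ\Psi$. The constant term of $\Psi f$ is $f$. Thus $v'$ is a discrete valuation with $v'\le v$ on $\OO(V_g)$, and so $v'=v$ on the units of this ring. Moreover $v'(f)\ge\min\{v(f),\gamma\}$ on $\OO(V)$. In particular, $v'(I)=v(I)$ and $v'(\Delta')=v(\Delta')\le C\gamma$.

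By \eqref{e_ode}, the derivations $\partial_{z_l}\circ\Psi$ are tangent to $\phi$. Hence $\det(\partial_{z_l}\Psi f_i)=J\cdot\Psi(\phi(f))$ for some $J$ independent of $f_1,\dots,f_r$. Taking $f_i=y_i$ gives $\tilde v(J)=-v(\phi)$. Differentiation does not decrease $\tilde v$, and so $v'(\phi)\ge v(\phi)$.

Finally, the Jacobian matrix of $\Psi y$ with respect to $(z,\zeta)$ is block triangular, and its determinant has value at most $-v(\phi)+C\gamma$. The same argument gives $A_\eta(v')\le-v(\phi)+C\gamma$. By Lemma \ref{l_approx}, $v'$ is divisorial.
\end{proof}

\begin{proposition}\label{p_finite}
Set-up as above.
\begin{enumerate}
\item The union of the lc centres contained in $\Sigma$ is a finite union of lc centres.
\item If it is empty, then there is $\e>0$ such that $a(v)\ge\e v(I_\Sigma)$ for all finite $v$ on $V$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $v_\alpha$ be a net of divisorial valuations on $V$ with $v_\alpha(I)=1$ and $a(v_\alpha)\to0$. The valuations $v'_\alpha$ of Lemma \ref{l_thick} have bounded log discrepancy. Since $V$ is klt, their values on each non-zero function are bounded. So a subnet converges to a valuation $v$ with $v(I)=1$. By semi-continuity, $v$ is finite and $a(v)=0$. By Proposition \ref{p_div}, its centre is an lc centre contained in $\Sigma$. Together with Lemma \ref{l_approx}, this proves (2).

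Now let $W$ be a component of the closure of the union in (1). Choose the $v_\alpha$ to be lc places whose centres lie in $W$ and eventually are not contained in any given proper closed subset of $W$. If $f|_W\ne0$, then eventually $v'_\alpha(f)\le v_\alpha(f)=0$. Thus the centre of $v$ contains $W$, and hence equals $W$.
\end{proof}

\subsection{Limits of leaves}

\begin{proposition}\label{p_leaf}
Let $V$ be a normal affine variety with a $\Gm$-action which has a fixed point $y$, and let $\xi$ be the generating vector field. Let $\eta$ be a homogeneous volume form with trivial divisor, and let $\psi$ be a homogeneous Pfaff field of rank $\rho\ge1$ without poles. Let $\Sigma\subsetneq V$ be a closed subset outside which $V$ is smooth and $\xi\wedge\psi\ne0$.

Then there are finite valuations $u_s$ on $V$ with $u_s(\psi)\ge-\rho$ and $u_s(I_\Sigma)\to\infty$.
\end{proposition}
\begin{proof}
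Fix an integer $s>0$. At a point $p\notin\Sigma$, take analytic coordinates adapted to the foliation. Give weight $1$ to the $\rho$ coordinates along the leaves and weight $s$ to the first integrals. Let $J^k_p\subset\OO(V)$ be the ideal of functions of weight at least $k$. These ideals have the following properties:
\begin{enumerate}
\item $J^k$ has colength $\asymp k^{\dim V}$ as $k\to\infty$, and $J^s$ has colength $\binom{s+\rho-1}{\rho}$;
\item $\partial J^k\subset J^{k-1}$ for every regular derivation $\partial$ tangent to $\psi$; and
\item $R=\bigoplus_{k\in\Z}J^kt^{-k}$ is a ring, which is stable for $t^\rho\psi$ and for $t^{s\dim V}\eta^{-1}\wedge t\partial_t$.
\end{enumerate}
The last property follows from Lemma \ref{l_deg}(1).

Let $p\to y$ along a sequence such that each $J^k_p$ converges in the Hilbert scheme of points. Then pass to initial ideals for the grading of $\OO(V)$. Both operations preserve colengths and inclusions of the form $P(J^{k_1},\dots,J^{k_N})\subset J^k$, with $P$ multilinear and homogeneous. We obtain homogeneous ideals $J^k\supset\mathfrak m_y^k$ satisfying (1)--(3).

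For $0\ne g\in\OO(V)$, the ideal $(g^j)+\mathfrak m_y^k$ has colength $O(jk^{\dim V-1})$. By (1), the first alternative of Proposition \ref{p_val} fails for $h=1/t$. So there is a regular valuation, non-negative on $R$, whose value on $t$ is one. Since $t$ is a first integral, Lemma \ref{l_reg} shows that this valuation is finite and non-negative on $t^\rho\psi$. Its restriction $u_s$ to $\C(V)$ is finite, and satisfies $u_s(\psi)\ge-\rho$ and $u_s(J^k)\ge k$.

\medskip

Let $g=(\xi\wedge\psi)(x_0,\dots,x_\rho)\ne0$, where $x_i\in\OO(V)$. Omitting one argument, we obtain derivations $\partial_j$ with $\partial_jx_i=g\delta_{ij}$ and $\partial_jJ^k\subset J^{k-1}$. If $P$ is a polynomial and $g^eP(x)\in J^k$, it follows that $g^{e+2}\,\partial P/\partial x_j\in J^{k-1}$.

By (1), $J^s$ contains a non-zero polynomial in $x_0,\dots,x_\rho$ of degree $d=O(s^{\rho/(\rho+1)})$. Hence $g^{2d}\in J^{s-d}$ and $u_s(g)\ge(s-d)/2d\to\infty$. Finitely many such $g$ generate an ideal containing a power of $I_\Sigma$, and we may conclude.
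\end{proof}

\section{Termination}\label{s_term}

By Theorem \ref{t_run}, to prove Theorem \ref{t_main} it remains to exclude an infinite MMP with scaling such that $\lambda_j\to0$. We suppose that one exists, and denote its varieties by $\overline X_j$ and its log canonical divisors by $\overline D_j$.

\subsection{Special termination}
An {\bf admissible sequence} is an infinite sequence of $D$-flips $X_i\to Z_i\leftarrow X_{i+1}$ of extremal rays such that
\begin{enumerate}
\item $X_i$ is $\Q$-factorial and klt, and $X_i\to Z_i$ is of Fano type;
\item $(\F_i,\Delta_i)$ and $(X_i,\Delta_i+B_i)$ are log canonical, where the $B_i$ are the strict transforms of a reduced invariant divisor; and
\item there are indices $i(j)\to\infty$ and birational morphisms $X_{i(j)}\to\overline X_j$, for $j\gg0$, compatible with the identifications of function fields, such that $D_{i(j)}$ is the pull-back of $\overline D_j$.
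\end{enumerate}
The $X_i$ need not be projective. By Corollary \ref{c_pair}, a tail of $(\overline X_j)$ is admissible, with $B_i=0$. We may {\bf truncate} an admissible sequence, and we may {\bf shrink} it by removing a closed subset whose strict transforms avoid all the flipping loci.

A flip does not decrease $a(v)$, and it increases it exactly when $v$ is centred in the flipping locus \cite[Lemma 3.38]{KM98}. So every lc centre of $(\F_{i+1},\Delta_{i+1})$ is the strict transform of an lc centre of $(\F_i,\Delta_i)$, and the flip is an isomorphism at its generic point. By Corollary \ref{c_pair}, it suffices to check (2) for $i=0$. A subvariety is {\bf persistent} if none of its strict transforms lies in a flipping locus.

A {\bf stratum} of codimension $k$ is a component of the intersection of $k$ distinct components $E_1,\dots,E_k$ of $\lfloor\Delta_0+B_0\rfloor$. It does have codimension $k$, and it is an lc centre of $(X_0,\Delta_0+B_0)$ if $k>0$. For $k=0$ it is $X_0$.

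\begin{theorem}\label{t_special}
Let $S$ be a persistent stratum of an admissible sequence.

Then only finitely many flipping loci meet the strict transforms $S_i$ of $S$.
\end{theorem}

The case $k=0$ is absurd for an infinite sequence, so this implies Theorem \ref{t_main}. We argue by descending induction on $k$, the case of a point being clear. For the rest of the paper we fix $S$ and assume the result in codimension $k+1$. We may assume that $B$ is the sum of those $E_j$ which are invariant.

\begin{lemma}\label{l_smaller}
Let $W\subsetneq S$ be a persistent lc centre of $(\F_0,\Delta_0)$.

Then only finitely many flipping loci meet the strict transforms of $W$.
\end{lemma}
\begin{proof}
We use induction on $\dim W$. By ACC for log canonical thresholds \cite[Theorem 1.1]{HMX14}, there is a rational $0<\e<1$ with the following property. If $Y$ is $\Q$-factorial of dimension $\dim X_0$, the coefficients of $\Xi$ are $1$ or coefficients of $\Delta_0$, and $(Y,(1-\e)\Xi)$ is klt, then $(Y,\Xi)$ is log canonical.

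Let $v$ be an lc place with centre $W$. On each $X_i$ consider its valuation ideals $\fa_\bullet$ and $\Theta_i=(1-\e)(\Delta_i+B_i)$. By Proposition \ref{p_div}, there are an lc place $\ord_E$ with centre $W$ and a rational number $c>0$, smaller than the threshold at the generic point of $W$, such that
\[
A_{X_i,\Theta_i}(\ord_E)-c\,\ord_E(\fa_\bullet)<\e.
\]

Let $T_i\subsetneq W_i$ be the locus where the threshold is at most $c$. By Proposition \ref{p_div}, its components are lc centres. So each component of $T_{i+1}$ is the strict transform of a component of $T_i$. After truncating, they are all persistent and, by induction, disjoint from the flipping loci. After shrinking, we may assume that $T_i=\emptyset$.

Then $(X_0,\Theta_0+\fa_m^{c/m})$ is klt for $m$ sufficiently divisible, and $E$ has log discrepancy less than $\e$. By \cite[Corollary 1.4.3]{BCHM}, there is a birational Fano type contraction $Y\to X_0$, with $Y$ $\Q$-factorial, which extracts only $E$. We take the identity if $E$ is a divisor on $X_0$. If $E$ is not already a component of $\lfloor\Delta+B\rfloor$, we add it to the strict transform of $B_0$ if it is invariant, and to that of $\Delta_0$ otherwise. Then $D_Y$ is the pull-back of $D_0$, and $(Y,\Delta_Y+B_Y)$ is log canonical by the choice of $\e$. The intersection of $E$ with the strict transform of $S$ has a component $S'$ which dominates $W$. It is a stratum of codimension $k+1$.

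\medskip

By Corollary \ref{c_FT} with $N=0$, the variety $Y$ is of Fano type over $Z_0$. We run a $D_Y$-MMP over $Z_0$. It is an isomorphism away from the image of the flipping locus of $X_0$, so it consists of flips. Its outcome has a crepant Fano type contraction onto the ample model $X_1$. Repeating, we obtain an admissible sequence in which $S'$ is persistent. By induction on $k$, its flips eventually avoid $S'$.

Suppose that a point of $W_i$ lies in the flipping locus of $X_i$. A valuation centred at a point of the strict transform of $S'$ above it has its log discrepancy increased. So one of the corresponding lifted flips meets $S'$. Thus this happens only finitely often.
\end{proof}

By Corollary \ref{c_pair}, the lc centres of $(X_i,\Delta_i+B_i)$ are lc centres of the foliated pair. They are finite in number. After truncating, applying Lemma \ref{l_smaller} and shrinking, we may assume that they are all persistent and that none is properly contained in $S$. We set
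\[
L_i\coloneqq K_{X_i}+\Delta_i+B_i,\qquad\Delta'\coloneqq\Delta+B-\sum E_j.
\]

\subsection{Adjunction on the normal bundle}
Fix $\Lambda$ as in Section \ref{s_grad}, containing $E_1,\dots,E_k$. We use the same $\Lambda$ on every $X_i$, and denote its torus by $T$. A {\bf chart} is a morphism $X\to Z$ with $Z$ affine, such that $X$ meets $S_i$. It is required to be either the restriction of $X_i\to Z_i$ over an open subset, or the identity of an open subset of $X_i$. We write $X^+$ for the flip in the first case and for $X$ in the second.

Given a chart, let $\cY\coloneqq\Spec R(X,\Lambda)=\Spec R(X^+,\Lambda)$. Since $-D$ is ample over $Z$, the variety $\widetilde X$ is the open subset of $\cY$ where some section of a positive multiple of $-D$ does not vanish. Its complement has codimension at least two. The fibres of $\widetilde X\to X$ are $T$-orbits. We use the same names for divisors on $X$ and their pull-backs to $\cY$. Let $\cS\subset\cY$ be the closure of the preimage of $S$, and set $x_j\coloneqq\chi^{E_j}$.

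Let $\tilde u$ be a homogeneous valuation on $\cY$, restricting to $u$ on $X$. For $N\in\Lambda_\Q$, let $m\tau(N)$ be the value of $\tilde u$ on a generator of $\OO_X(mN)\chi^{mN}$ at the centre of $u$. Then $\tau$ is linear, and it is non-negative on divisors which are semi-ample over $Z$. By \eqref{e_hom}, the log discrepancies of $(\tilde\phi,\Delta)$ and $(\cY,\Delta+B)$ are
\begin{equation}\label{e_cox}
a_\cY(\tilde u)=a(u)-\tau(D),\qquad A_{\cY,\Delta+B}(\tilde u)=A_{X,\Delta+B}(u)-\tau(L).
\end{equation}
We define $\tau^+$ in the same way using $X^+$, and we use the same notation for valuations on $\cS$.

\begin{lemma}\label{l_cox}
\begin{enumerate}
\item $(\tilde\phi,\Delta)$ is log canonical on $\cY$. Each of its $T$-invariant lc centres is the closure of the preimage of an lc centre of $(\F,\Delta)$.
\item $\cY$ is Gorenstein and klt, $(\cY,\Delta+B)$ is log canonical, and none of its lc centres is properly contained in $\cS$.
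\item $\cS$ is normal, and it is a connected component of the scheme $\{x_1=\dots=x_k=0\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By homogenisation, it suffices to consider homogeneous divisorial valuations $\tilde u$. Every degree occurs in $R(X,\Lambda)$, so $u$ is non-trivial. We have $\tau(D)\le0$, with equality only if $\tilde u$ is on $\widetilde X$. So (1) follows from \eqref{e_cox}.

Choose $0\le\Theta\sim_\Q-K_X$ with $(X,\Theta)$ klt. The section defining $\Theta$ is regular on $\cY$, and so $A_\cY(\tilde u)\ge A_{X,\Theta}(u)>0$. As $\dv\tilde\eta=0$, the variety $\cY$ is Gorenstein and klt.

On one of $X$ and $X^+$ the divisor $-L$ is semi-ample over $Z$. By \eqref{e_cox} on that side, $(\cY,\Delta+B)$ is log canonical, and its homogeneous lc places restrict to lc places. The centres of the latter are persistent, so $\cY=\widetilde X$ over their generic points. This proves (2). Item (3) follows from the general properties of lc centres.
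\end{proof}

In particular, $x_1,\dots,x_k$ are regular parameters at the generic point of $\cS$, and $\cS\not\subset{\rm Supp}\,\Delta'$. The residue $\eta_\cS$ of $\tilde\eta/x_1\cdots x_k$ generates the canonical sheaf of $\cS$. We set
\[
V\coloneqq\cS\times\Gm^k,\qquad\eta_V\coloneqq\eta_\cS\wedge\bigwedge d\log x_j,
\]
and regard $V$ as an open subset of the normal bundle of $\cS$.

The Pfaff field $\phi'\coloneqq\tilde\phi\prod x_j^{\epsilon(E_j)}$ is logarithmic along each $E_j$. Thus, if $f$ denotes regular functions, $\phi'(x_{j_1},\dots,x_{j_p},f)/x_{j_1}\cdots x_{j_p}$ is regular on $\cY$. Restricting these functions to $\cS$ defines a $\Gm^k$-invariant multi-vector field $\phi_V$ on $V$ without poles. By log canonicity, the order of $\phi'$ along $\cS$ in the sense of \eqref{e_mon} is zero. So $\phi_V$ is the initial form of $\phi'$, and it is a Pfaff field by Lemma \ref{l_deg}. For $k=0$ we simply have $V=\cS=\cY$ and $\phi_V=\tilde\phi$.

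\begin{lemma}\label{l_adj}
The pair $(\cS,\Delta'|_\cS)$ is klt and $(\phi_V,\Delta'|_V)$ is log canonical. Each $T\times\Gm^k$-invariant lc centre of the latter is the closure of the preimage of an lc centre $W\subsetneq S$ of $(\F,\Delta)$.
\end{lemma}
\begin{proof}
By homogenisation, we need only consider valuations $u=\ord_P$ on $\cS$, extended homogeneously to $V$ by $u(x_j)=0$. Take a log resolution of $(\cY,\Delta+B)$ which is an isomorphism at the generic point of $\cS$, and such that $P$ is a divisor on the strict transform of $\cS$. At the generic point of $P$ there are regular parameters $x'_1,\dots,x'_k,y$ such that $x_j$ is a unit times $x'_jy^{e_j}$. Let $u_m$ be the monomial valuation with weights $(m,\dots,m,1)$.

Let $g$ be regular at the generic point of $\cS$. If $g|_\cS\ne0$, then $u_m(g)=u(g|_\cS)$ for $m\gg0$, and otherwise $u_m(g)\to\infty$. Thus, for $m\gg0$, the valuations $u$ and $u_m$ have the same centre and, by \eqref{e_mon},
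\[
-u(\phi_V)-u(\Delta')=a_\cY(u_m),\qquad A_{\cS,\Delta'}(u)=A_{\cY,\Delta+B}(u_m).
\]
We conclude by Lemma \ref{l_cox}.
\end{proof}

The residue along $\cS$ of a local generator of $mL_i$ is $T$-invariant, so it defines a pluricanonical form on $S_i$. This gives the classical different $\Theta_i$, with $K_{S_i}+\Theta_i\sim_\Q L_i|_{S_i}$. As in \eqref{e_cox}, for homogeneous $\tilde u$ on $\cS$ we have
\begin{equation}\label{e_diff}
A_{\cS,\Delta'}(\tilde u)=A_{S_i,\Theta_i}(u)-\tau(L).
\end{equation}
Using the charts with $X=Z$, we see that $(S_i,\Theta_i)$ is klt.

Suppose that $z\in Z_i$ is the image of a point of $S_i$ in the flipping locus, and take a chart around $z$. Let $C$ be a flipping curve over $z$. A multiple of $N\mapsto N\cdot C$ is a homomorphism $\xi\colon\Lambda\to\Z$, that is, a one-parameter subgroup of $T$. It has a fixed point in $\cS$. Indeed, consider the ideal generated by the ideal of $\cS$, by $\mathfrak m_z$ and by all the sections of degree $N$ with $\xi(N)\ne0$. The product of two sections of degrees $N$ and $-N$ vanishes on $C$. So the degree zero part of this ideal is $\mathfrak m_z$, and the ideal is proper.

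\begin{lemma}\label{l_classical}
For $i\gg0$, if the flipping locus of $X_i$ meets $S_i$, then $L_i\cdot C=D_i\cdot C<0$.
\end{lemma}
\begin{proof}
For any chart, let $\Sigma\subsetneq V$ be the union of $\sing V$, the zeros of $\phi_V$, the support of $\Delta'$, and the locus where the tangent spaces of the foliation and of the $\Gm^k$-orbits meet in more than the generic dimension. It is closed and invariant under $T\times\Gm^k$.

By homogenisation, the maximal lc centres contained in $\Sigma$ are invariant. Cover $S_0$ by finitely many charts with $X=Z$. By Proposition \ref{p_finite} and Lemma \ref{l_adj}, there are lc centres $W_1,\dots,W_s\subsetneq S_0$ such that,  on these charts, every lc centre contained in $\Sigma$ lies over some $W_l$. By Lemma \ref{l_smaller}, for $i\gg0$, each $W_l$ either has been contained in an earlier flipping locus, or avoids that of $X_i$.

Take such an $i$ and a chart around $z$ which avoids the remaining $W_l$. Then no lc centre is contained in $\Sigma$. Indeed, a maximal one would lie over an lc centre of $(\F_i,\Delta_i)$, and $X_0\dashrightarrow X_i$ is an isomorphism at the generic point of the latter. By Proposition \ref{p_finite}, there is $\e>0$ such that
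\begin{equation}\label{e_klt}
-u(\phi_V)\ge\e u(I_\Sigma)\qquad\text{for all finite $u$ on $V$}.
\end{equation}

\medskip

Let $\xi'$ be the vector field on $V$ given by the action of $\xi$ on $\cS$, and let $\zeta\coloneqq\sum\xi(E_j)x_j\partial_{x_j}$. The orbits of $T$ are tangent to $\tilde\phi$, so $\xi_0\coloneqq\xi'+\zeta$ is tangent to $\phi_V$. The form $\omega\coloneqq\iota_{\phi_V}\eta_V$ is $\Gm^k$-invariant and has degree $D-L$. Thus
\[
\iota_{\xi_0}d\omega=\nu\omega,\qquad\text{where }\nu\coloneqq\xi(D-L).
\]
Suppose that $\nu\ne0$. Then $\psi\coloneqq\delta\phi_V$ is a homogeneous Pfaff field without poles, and $\phi_V=\pm\nu^{-1}\xi_0\wedge\psi$.

We claim that $\xi'\wedge\psi\ne0$ at every point $p\notin\Sigma$. Near $p$ we may write $d\omega=\alpha\wedge\omega$ with $\alpha(\xi_0)=\nu$. Then $\psi$ defines the kernel of $\alpha$ in the tangent bundle of the foliation. If $\xi'(p)$ lies in this kernel, then $\zeta(p)$ is tangent to the foliation and $\alpha(\zeta(p))=\nu$. By the definition of $\Sigma$, we may extend $\zeta(p)$ to a vector field $\zeta'=\sum c_jx_j\partial_{x_j}$ tangent to the foliation, where the $c_j$ are local functions on $\cS$. On $\Gm^k$-invariant forms, the Lie derivative along $\zeta'$ is $\OO_\cS$-linear and nilpotent, as it replaces $d\log x_j$ by $dc_j$. But it sends $\omega$ to $\alpha(\zeta')\omega$. Hence $\alpha(\zeta')=0$, a contradiction, and the claim follows.

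We now apply Proposition \ref{p_leaf} to $\xi'$ and $\psi$, and homogenise the valuations $u_s$ with respect to $T\times\Gm^k$. Then $\xi_0$ does not decrease $u_s$. So $u_s(\phi_V)\ge u_s(\psi)$ is bounded below, while $u_s(I_\Sigma)\to\infty$. This contradicts \eqref{e_klt}. Thus $\nu=0$, as required.
\end{proof}

\subsection{End of the proof}\label{s_end}

\begin{proof}[Proof of Theorem \ref{t_special}]
Suppose that infinitely many flipping loci meet $S_i$. After truncating, Lemma \ref{l_classical} and the negativity lemma show that $A_{S_i,\Theta_i}(u)$ is non-decreasing in $i$, for every valuation $u$ on $S_0$.

Let $\widehat S$ be a smooth projective model of $S$ with a morphism to $\overline X_0$, and which contains a log resolution of $(S_0,\Theta_0)$ as an open subset. Since $(S_0,\Theta_0)$ is klt, there is a constant $C_0$ such that
\begin{equation}\label{e_comp}
A_{\widehat S}(u)\le C_0A_{S_i,\Theta_i}(u)\quad\text{for all $i$ and all divisorial $u$ on $S_0$}.
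\end{equation}
The variety $S$ is $X_0$ or a persistent lc centre. So the divisors $\overline D_0-D_i$, and the divisors $F(t)$ of \eqref{e_F}, vanish over its generic point, and we may restrict them to models of $S$. Let $e_i(u)$ and $f_t(u)$ be the values of these restrictions at $u$. By \eqref{e_F} and Condition (3) of admissibility, $e_i\le\sup_tf_t$, and for each $t>0$ we have $f_t\le e_i$ for $i\gg0$.

Fix a positive integer $s$. Let $\mathcal J_{s,t}\subset\OO_{\widehat S}$ be the multiplier ideal, with exponent $s/k$, of the pull-back of the base ideal of $|k(\overline D_0+tH)|$, for $k$ sufficiently divisible. These ideals decrease as $t\to0$. By Nadel vanishing and Castelnuovo--Mumford regularity, those with $t\le1$ become globally generated after twisting by a single line bundle. So they are equal to a fixed ideal $\mathcal J_s$ for small $t$. By \eqref{e_mult}, there is $i_s$ such that
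\begin{equation}\label{e_squeeze}
0\le e_i(u)-u(\mathcal J_s)/s\le A_{\widehat S}(u)/s
\end{equation}
for all $i\ge i_s$ and all divisorial $u$ on $S_0$.

Choose a countable algebraically closed field over which $\widehat S$ and all the $\mathcal J_s$ are defined, and let $K_0$ be the function field of $\widehat S$ over it. Let $\mathcal E\subset\mathbb R$ be the set of those limits $\lim_su(\mathcal J_s)/s$ which exist, where $u$ is a $\Z$-valued divisorial or trivial valuation of $K_0$. This set is countable. Fix $m$ such that $m\overline D_0$ is Cartier and $mD\in\Lambda$, and choose $\alpha\in\mathbb R$ such that
\begin{equation}\label{e_alpha}
-\ell\alpha\notin m\mathcal E+\Z\qquad\text{for all positive integers }\ell.
\end{equation}

\medskip

For each flip which meets $S_i$, choose a chart, a one-parameter subgroup $\xi_i$ and a fixed point $o_i\in\cS_i$ as above. By Lemmas \ref{l_cox} and \ref{l_adj}, the germs $(\cS_i,o_i)$ are Gorenstein and klt of fixed dimension, with semi-invariant canonical generator $\eta_{\cS_i}$. As $\xi_i(mD)\ne0$, there are rational numbers $\theta_i$ such that $\alpha_i\coloneqq\theta_i\,\xi_i(mD)\to\alpha$.

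Apply Theorem \ref{t_phase} to the action of $e^{2\pi\sqrt{-1}\theta_i}$ through $\xi_i$, and homogenise. Along a subsequence, we obtain homogeneous valuations $\tilde u_i$ on $\cS_i$ with $A_{\cS_i}(\tilde u_i)\le C$. Their restrictions $u_i$ to $\C(S)$ are $\Z$-valued, and their values on elements of degree $mD$ are congruent to $\ell\alpha_i$ modulo $\Z$.

By Lemma \ref{l_classical}, $\tau(L)\le0$. So \eqref{e_diff} and \eqref{e_comp} give $A_{\widehat S}(u_i)\le C_0C$. Let $mb_i$ be the value of $\tilde u_i$ on a local generator of $m\overline D_0$ at the centre of $u_i$ on $\overline X_0$. Then $mb_i\equiv\ell\alpha_i$ modulo $\Z$, and
\[
b_i+e_i(u_i)=\tau(D)\le0\le\tau^+(D)=b_i+e_{i+1}(u_i).
\]
By \eqref{e_squeeze}, it follows that
\begin{equation}\label{e_last}
|b_i+u_i(\mathcal J_s)/s|\le C_0C/s\qquad\text{for }i\ge i_s.
\end{equation}

Since the $u_i$ have bounded log discrepancy, the integers $u_i(f)$ are bounded for each $f\in K_0^*$. After passing to a diagonal subsequence, they are eventually constant. Their limits define a $\Z$-valued valuation $u$ of $K_0$, which is finite by semi-continuity. By the proof of Lemma \ref{l_approx}(2), it is divisorial or trivial. For each $s$ we have $u_i(\mathcal J_s)=u(\mathcal J_s)$ for $i\gg0$. Thus \eqref{e_last} shows that $-b_i$ converges to $\lim_su(\mathcal J_s)/s\in\mathcal E$. Hence $-\ell\alpha\in m\mathcal E+\Z$, contradicting \eqref{e_alpha}.

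This proves Theorem \ref{t_special}, and Theorem \ref{t_main} follows.
\end{proof}

\end{document}
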